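\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\eps{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Notation}[Theorem]{Notation}

\title{Infinite dimensional Dirichlet processes and the KPZ equation:\\
uniqueness of energy solutions and the critical rate $1/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

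\begin{abstract}
An energy solution of the stochastic Burgers (or KPZ) equation is an infinite dimensional Dirichlet process whose zero quadratic variation part is defined via regularization. We prove that energy solutions in the original sense of Gon\c calves and Jara are unique. No hypothesis on the time reversed process is needed.

This follows from a sharp result which does not require stationarity either. Suppose that the regularized nonlinearity converges with rate $\gamma$; energy solutions have $\gamma=1/2$. If $\gamma>1/8$, every solution with linear growth is the Cole--Hopf solution. If $\gamma=1/8$, uniqueness fails, even among adapted solutions. The uniqueness proof rests on a deterministic maximum principle.
\end{abstract}

\medskip
{\bf 2020 AMS Math Classification:} 60H17, 60H15, 60H05, 35B50.

\section{Introduction}

In the calculus via regularization \cite{RV}, a derivative which does not exist is replaced by a difference quotient with step $\eps$, and $\eps$ is sent to zero. For instance, the quadratic variation of a real continuous process $X$ is the limit in probability of $\eps^{-1}\int_0^\cdot (X(r+\eps)-X(r))^2\ud r$. One calls $X$ a \emph{Dirichlet process} \cite{Fo} if it differs from a local martingale by a process for which this limit vanishes. Fabbri and Russo \cite{FR} carried these notions to Hilbert spaces, with the aim of obtaining a calculus for those solutions of stochastic partial differential equations which are not semimartingales. They showed that mild solutions are Dirichlet processes in a suitable sense, called $\chi$-Dirichlet.

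In \cite{FR} the process is given in advance by a convolution formula, and its decomposition is a consequence. We study the converse question. Suppose that an equation is so singular that its drift can only be defined via regularization. Does the Dirichlet decomposition determine the process?

The main instance of this question is the KPZ equation
\begin{equation}\label{KPZ}
\partial_t h=\partial_x^2h+\big((\partial_xh)^2-\infty\big)+\sqrt2\,\xi ,\qquad (t,x)\in(0,T)\times\R,
\end{equation}
where $\xi$ is a space-time white noise, together with the stochastic Burgers equation for $u=\partial_xh$. We recall the notion of solution introduced by Gon\c calves and Jara \cite{GJ}. We work on a filtered probability space $(\Omega,\mathscr F,(\mathscr F_t),\P)$ satisfying the usual conditions.

\begin{Definition}\label{def:energy}
An adapted process $(u_t)_{t\in[0,T]}$ with continuous paths in $\mathcal S'(\R)$ is a {\bf stationary energy solution} if the following holds.
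\begin{itemize}
\item[(S)] For each $t$, $u_t$ is a white noise on $\R$ with unit variance.
\item[(E)] Set
\[
\cN^\eps_t(\psi):=\int_0^t\int_\R\Big(u_r\big(\eps^{-1}1_{(x,x+\eps]}\big)^2-\eps^{-1}\Big)\psi(x)\ud x\ud r,\qquad \cN^\eps_{s,t}:=\cN^\eps_t-\cN^\eps_s .
\]
There is $C$ such that, for all $0<\eps'<\eps\le1$, $s<t$ and $\varphi\in C_c^\infty(\R)$,
\[
\E\big|\cN^\eps_{s,t}(\varphi')-\cN^{\eps'}_{s,t}(\varphi')\big|^2\le C\eps\,(t-s)\|\varphi'\|_{L^2}^2 .
\]
\item[(M)] Let $\cN_t(\varphi')$ be the limit in $L^2(\Omega)$ of $\cN_t^\eps(\varphi')$. Then
\[
M_t(\varphi):=u_t(\varphi)-u_0(\varphi)-\int_0^tu_r(\varphi'')\ud r+\cN_t(\varphi')
\]
is a continuous martingale with quadratic variation $2t\|\varphi'\|^2_{L^2}$.
\end{itemize}
\end{Definition}

The definition in \cite{GJ} also contains a bound on $\int_s^t u_r(\varphi'')\ud r$, which we shall not need. The process $\cN$ has zero quadratic variation, so that $u$ is an infinite dimensional Dirichlet process; see Remark \ref{rm:chi}.

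Gon\c calves and Jara proved that the limit points of the equilibrium fluctuations of many weakly asymmetric particle systems are energy solutions. They left uniqueness open. Gubinelli and Jara \cite{GuJ} added the requirement that the time reversed process solve a similar martingale problem. Gubinelli and Perkowski \cite{GP} proved uniqueness in this a priori smaller class, by means of the It\^o formula for Dirichlet processes. The later theorems of \cite{GPgen,GPP} assume, in place of time reversal, estimates for the time integrals of all cylinder functions. All these results depend on the Gaussian invariant measure. The pathwise theories \cite{Ha,GPrel,PR} do not, but they give uniqueness among functions which have a prescribed expansion in terms of the noise. As far as we know, uniqueness under Definition \ref{def:energy} alone has remained open.

\subsection*{The contributions of the work}

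Write $\nabla_\eps h(t,x):=\eps^{-1}(h(t,x+\eps)-h(t,x))$ and replace the nonlinearity in \eqref{KPZ} by $(\nabla_\eps h)^2-\eps^{-1}$. We say that a function with the spatial regularity of Brownian motion is a \emph{solution with rate $\gamma$} if the resulting error, tested at a scale $\delta\ge\eps$, has size at most $(\eps/\delta)^\gamma\delta^{-1}$; see Definition \ref{def:rate}. This is a property of a single path. We prove three results.

\begin{itemize}
\item[(i)] If $\gamma>1/8$, a solution with rate $\gamma$ and linear growth coincides with the Cole--Hopf solution (Theorem \ref{th:unique}). It is not assumed to be stationary, or even adapted.
\item[(ii)] Stationary energy solutions have rate $1/2$. Hence they are unique, pathwise and in law (Corollary \ref{cor:GJ}). This answers the question of \cite{GJ}.
\item[(iii)] The exponent $1/8$ is optimal. There are adapted solutions with rate $1/8$ which are close to any given smooth, compactly supported perturbation of the stationary Cole--Hopf solution (Theorem \ref{th:nonunique}). So the Dirichlet decomposition and the mere convergence of the regularized drift do not determine the process.
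\end{itemize}

The main tool is a deterministic maximum principle, Theorem \ref{th:max}. The difference $w$ of two solutions formally solves a linear equation with a distributional drift. The rate allows us to choose $\eps$ as a power of the scale $\delta$ under study, and this improves the regularity of $w$. The improvement can be repeated up to the exponent $3/2$ exactly when $\gamma>1/8$. At a point where $\partial_xw=0$ it can be repeated twice more. At such a point $w$ has a second order expansion and solves the heat equation, which is all that the classical proof of the maximum principle needs.

Several ideas come from elsewhere. Additional regularity of the difference of two solutions near its zeros is the basis of the uniqueness proof of Mytnik and Perkins \cite{MP} for stochastic heat equations. For the solutions constructed in \cite{Ha}, the regularity $3/2$ of differences is known, and our decomposition of the heat kernel is of the kind used in the pathwise theories. The construction in (iii) is a convex integration scheme, in the spirit of \cite{Ch,DS} and, for singular noise, of \cite{HZZ}. A related failure of uniqueness for finite dimensional equations with distributional drift appears in \cite{KP}.

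\medskip
Section \ref{sec:sol} defines solutions with a rate and states the known facts that we use. Section \ref{sec:max} proves the maximum principle, and Section \ref{sec:energy} applies it to uniqueness. Section \ref{sec:non} contains the counterexample. Elementary estimates on test functions are collected in Appendix \ref{app}.

\section{Solutions via regularization}\label{sec:sol}

\subsection{Solutions with a rate}

We set $\cL:=\partial_t-\partial_x^2$ and $O_T:=(0,T)\times\R$. For $z=(t,x)$ let $|z|:=|t|^{1/2}\vee|x|$. We denote by $B(z,r)$ the closed ball for this distance, which has area $4r^3$, and by $\Av_{z,r}f$ the mean of $f$ over $B(z,r)$. For a function $\Phi$ on $\R^2$ we write $\Phi_\delta(t,x):=\delta^{-3}\Phi(t/\delta^2,x/\delta)$.

Let $\mathcal T$ be the set of smooth functions supported in $B(0,1)$ whose derivatives of order $0,\dots,4$ are bounded by $1$. If $f$ is a distribution on a neighbourhood of $B(z,\delta)$, we set
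\[
\cM_\delta f(z):=\sup_{\Phi\in\mathcal T}|f*\Phi_\delta(z)| .
\]

\begin{Notation}
Except in connection with Definition \ref{def:energy}, the scales $\eps,\delta,\mu$ belong to $\{2^{-n}:n\ge0\}$. Estimates on a compact subset of an open set are claimed for sufficiently small scales. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the scales. A minus sign after an exponent allows an arbitrarily small loss: $X\lesssim\eps^{a-}$ means that $X\le C_\kappa\eps^{a-\kappa}$ for every $\kappa>0$.
\end{Notation}

For an open set $O\subseteq\R^2$, let $\mathscr H(O)$ be the set of continuous $h\colon O\to\R$ such that, on every compact rectangle in $O$ and for every $\alpha\in(0,1/2)$, one has $|h(t,x)-h(t,y)|\le C|x-y|^\alpha$ for some $C$.

\begin{Definition}\label{def:rate}
Let $\xi$ be a distribution on $O$ and $\gamma\in(0,1/2]$. A function $h\in\mathscr H(O)$ is a {\bf solution with rate $\gamma$} of \eqref{KPZ} on $O$ if the distributions
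\[
R_\eps(h):=\cL h-\big((\nabla_\eps h)^2-\eps^{-1}\big)-\sqrt2\,\xi
\]
satisfy, for every compact $K\subset O$,
\begin{equation}\label{rate}
\|\cM_\delta R_\eps(h)\|_{L^2(K)}\lesssim\eps^{\gamma-}\,\delta^{-1-\gamma},\qquad\eps\le\delta .
\end{equation}
\end{Definition}

For $\eps=\delta$ the right-hand side is the size of $(\nabla_\delta h)^2$. Thus \eqref{rate} asks for a gain $(\eps/\delta)^\gamma$ over the natural size of the nonlinearity. A solution with rate $\gamma$ has every smaller rate.

\subsection{The Cole--Hopf solution}\label{sub:CH}

Let $W$ be a cylindrical Wiener process on $L^2(\R)$ and $\xi=\partial_tW$. Let $\mathcal E$ be the set of continuous functions on $\R$ with at most linear growth. For $f\in\mathcal E$ let $Z^f$ be the mild solution of the It\^o equation
\[
\ud Z=\partial_x^2Z\ud t+\sqrt2\,Z\ud W,\qquad Z(0,\cdot)=e^f .
\]
It is a.s.\ continuous and strictly positive on $[0,T]\times\R$, and it depends linearly and monotonically on the initial value $e^f$; see \cite{BC,BG,Mu}. Initial values independent of $W$ are treated by conditioning. We call
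\[
\bar h^f(t,x):=\log Z^f(t,x)+t/12
\]
the \emph{Cole--Hopf solution}. We use the following known result.

\begin{Theorem}[\cite{BG,GJ} and Section 2 of \cite{GP}]\label{th:known}
Let $\beta$ be a two-sided Brownian motion independent of $W$, and $h=\bar h^\beta$. Then $\partial_xh$ satisfies (S) and (E). Moreover, for $\psi\in C_c^\infty(\R)$ and $\cN_t(\psi):=\lim_{\eps\to0}\cN^\eps_t(\psi)$,
\begin{equation}\label{weak}
h_t(\psi)=h_0(\psi)+\int_0^th_r(\psi'')\ud r+\cN_t(\psi)+\sqrt2\,W_t(\psi)\qquad\text{a.s.}
\end{equation}
\end{Theorem}

In Section \ref{sec:non} only, we also need the first term of the local expansion of $\bar h^\beta$. The truncated heat kernel $J$ is defined in Appendix \ref{app}, and $\xi$ is extended by zero to negative times.

\begin{Theorem}[\cite{HL,PR}]\label{th:known2}
Let $Y:=\sqrt2\,J*\xi$. Almost surely, on every compact rectangle in $O_T$, the function $\bar h^\beta-Y$ is H\"older continuous in $x$ with every exponent less than $1$, uniformly in $t$.
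\end{Theorem}

\section{A maximum principle}\label{sec:max}

This section is deterministic. We fix two solutions $h^1,h^2$ with rate $\gamma$ on $O$, with the same $\xi$, and set
\[
w:=h^1-h^2,\qquad g:=h^1+h^2,\qquad F:=\cL w,\qquad F_\eps:=\nabla_\eps w\,\nabla_\eps g .
\]
Then $F-F_\eps=R_\eps(h^1)-R_\eps(h^2)$. By \eqref{rate} and Lemma \ref{lm:M}(ii), for $\eps\le\delta$,
\begin{equation}\label{ratep}
\|\cM_\delta(F-F_\eps)\|_{L^p(K)}\lesssim\eps^{\gamma-}\delta^{-m_p},
\qquad m_2:=1+\gamma,\quad m_p:=\tfrac52+\gamma\quad(2<p\le\infty).
\end{equation}
With the kernels $\rho,\sigma$ of Lemma \ref{lm:dec}, we have locally uniformly, for every small $\delta$,
\begin{equation}\label{dec}
w=w*\rho_\delta+\sum_{\mu\le\delta}w^\mu,\qquad w^\mu:=\mu^2F*\sigma_\mu,\qquad
|\partial_t^i\partial_x^jw^\mu|\le C_{ij}\,\mu^{2-2i-j}\cM_\mu F .
\end{equation}

\subsection{Regularity of the difference}

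\begin{Lemma}\label{lm:prod}
Let $\alpha\in(0,1/2)$ and let $K\subset O$ be compact. For $z\in K$ and $\eps\le\delta$,
\begin{equation}\label{prod}
\cM_\delta F_\eps(z)\lesssim\delta^{\alpha-1}\cM_{4\delta}(\partial_xw)(z)
+\sum_{\mu\le\delta}\mu^2(\mu\vee\eps)^{\alpha-2}\Av_{z,2\delta}\cM_{4\mu}F .
\end{equation}
\end{Lemma}

\begin{proof}
Let $v$ be smooth and $\eps\le\mu$. We claim that, for $z=(t,x)$ near $K$,
\begin{equation}\label{ibp}
\cM_\mu(\nabla_\eps v\,\nabla_\eps g)(z)\lesssim\mu^{\alpha-1}\sup_{B(z,2\mu)}\big(|\partial_xv|+\mu|\partial_x^2v|\big).
\end{equation}
Take $\Phi\in\mathcal T$ and set $\Psi:=\Phi_\mu(z-\cdot)\nabla_\eps v$. A change of variable gives
\[
\int\Psi\,\nabla_\eps g=\iint\frac{\Psi(s,y-\eps)-\Psi(s,y)}{\eps}\,\big(g(s,y)-g(s,x)\big)\ud y\ud s .
\]
The integrand is supported in $B(z,2\mu)$. Its second factor is $O(\mu^\alpha)$. Its first factor is bounded by $\|\partial_x\Psi\|_\infty$, hence by $C\mu^{-4}$ times the supremum in \eqref{ibp}. This proves the claim.

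We now insert \eqref{dec} in $F_\eps$. For $v=w*\rho_\delta$ we use \eqref{ibp} at scale $\delta$ and Lemma \ref{lm:M}(i); this gives the first term of \eqref{prod}. For $\eps\le\mu\le\delta$ the same two facts give
\[
\cM_\mu(\nabla_\eps w^\mu\,\nabla_\eps g)\lesssim\mu^\alpha\cM_{4\mu}F,
\]
and we pass to the scale $\delta$ by Lemma \ref{lm:M}(iii). For $\mu<\eps$ we use $|\nabla_\eps g|\lesssim\eps^{\alpha-1}$ and get
\[
\cM_\delta(\nabla_\eps w^\mu\,\nabla_\eps g)(z)\lesssim\eps^{\alpha-2}\Av_{z,2\delta}|w^\mu|
\lesssim\mu^2\eps^{\alpha-2}\Av_{z,2\delta}\cM_{4\mu}F .\qedhere
\]
\end{proof}

\begin{Proposition}\label{pr:reg}
Suppose that $\gamma>1/8$. Then $\cM_\delta F\lesssim\delta^{-1/2-}$ uniformly on compact subsets of $O$. In particular $\partial_xw$ exists and is continuous.
\end{Proposition}

\begin{proof}
For $p\in[2,\infty]$ and $\theta\ge0$, denote by $P(p,\theta)$ the statement that
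\[
\|\cM_\delta F\|_{L^p(K)}\lesssim\delta^{-1/2-\theta-}\qquad\text{for every compact }K\subset O .
\]
We have to prove $P(\infty,0)$. Since $|F_\delta|\lesssim\delta^{-1-}$, the choice $\eps=\delta$ in \eqref{ratep} gives $P(2,1/2)$.

\emph{Step 1.} We show that, for $\theta\le1/2$,
\begin{equation}\label{iter}
P(p,\theta)\quad\Longrightarrow\quad P\Big(p,\Big(\frac{m_p\theta}{\theta+\gamma}-\frac12\Big)^+\Big).
\end{equation}
Assume $P(p,\theta)$. Letting the derivative act either on $w^\mu$ or on the test function, we obtain
\[
\cM_{4\delta}(\partial_xw^\mu)(z)\lesssim\min(\mu,\mu^2/\delta)\Av_{z,4\delta}\cM_\mu F .
\]
We sum over $\mu\le\delta_0$, using \eqref{dec} at a fixed scale $\delta_0$. As $\theta\le1/2$, we find $\|\cM_{4\delta}(\partial_xw)\|_{L^p(K)}\lesssim\delta^{0-}$. Next we take $L^p$ norms in \eqref{prod}, with $\alpha$ close to $1/2$. The sum is dominated by its term $\mu=\eps$. Together with \eqref{ratep} this gives
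\[
\|\cM_\delta F\|_{L^p(K)}\lesssim\delta^{-1/2-}+\eps^{-\theta-}+\eps^{\gamma-}\delta^{-m_p},\qquad\eps\le\delta .
\]
We choose $\eps$ of order $\delta^{m_p/(\theta+\gamma)}$, which is allowed because $m_p>\theta+\gamma$. This proves \eqref{iter}.

\emph{Step 2.} For $p=2$ we have
\[
\theta-\Big(\frac{(1+\gamma)\theta}{\theta+\gamma}-\frac12\Big)
=\frac{(\theta-\frac14)^2+\frac12(\gamma-\frac18)}{\theta+\gamma}\ \ge\ \frac12\Big(\gamma-\frac18\Big)>0 .
\]
So finitely many applications of \eqref{iter} lead from $P(2,1/2)$ to $P(2,0)$.

\emph{Step 3.} Fix $\theta_0\in(0,1/2)$ with $m_\infty\theta_0/(\theta_0+\gamma)\le1/2$. Suppose that $P(p,0)$ holds and $0\le3/p-3/p'\le\theta_0$. Lemma \ref{lm:M}(ii) gives $P(p',\theta_0)$, and then \eqref{iter} gives $P(p',0)$. After finitely many steps we reach $P(\infty,0)$. Finally, $|\partial_xw^\mu|\lesssim\mu^{1/2-}$ is summable, so that $\partial_xw$ is continuous.
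\end{proof}

\subsection{Critical points}

The next proposition says that the singular drift has no effect at the points where $\partial_xw$ vanishes.

\begin{Proposition}\label{pr:crit}
Suppose that $\gamma>1/8$ and that $\partial_xw(z_0)=0$ at some $z_0=(t_0,x_0)\in O$. Then there is $c\in\R$ such that
\begin{equation}\label{taylor}
w(z)=w(z_0)+c\,(t-t_0)+\frac c2\,(x-x_0)^2+O\big(|z-z_0|^{7/3}\big).
\end{equation}
\end{Proposition}

\begin{proof}
We write $q:=\partial_xw$, and take all points in a small neighbourhood of $z_0$.

\emph{Step 1.} Consider the estimate
\begin{equation}\label{Q}
\cM_\delta F(z)\lesssim(|z-z_0|\vee\delta)^\nu\,\delta^{-1/2-}.
\end{equation}
By Proposition \ref{pr:reg} it holds for $\nu=0$. We show that if it holds for some $\nu\in[0,1/2]$, then it holds for $\nu+1/2$.

Let $r=|z-z_0|$. By \eqref{dec} and \eqref{Q},
\[
|\partial_xw^\mu(z)-\partial_xw^\mu(z_0)|\lesssim
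\begin{cases} r^\nu\mu^{1/2-},&\mu\le r,\\ r\,\mu^{\nu-1/2-},&\mu>r.\end{cases}
\]
We sum over $\mu\le\delta_0$, add the contribution $O(r)$ of the smooth function $w*\rho_{\delta_0}$, and use $q(z_0)=0$. This gives
\[
|q(z)|\lesssim|z-z_0|^{\nu+1/2-}.
\]
Now let $r=|z-z_0|\vee\delta$ and $\eps=\delta^N$, where $N$ is a fixed integer with $N\gamma>m_\infty+1$. By \eqref{ratep}, $\cM_\delta(F-F_\eps)(z)\lesssim\delta$. Lemma \ref{lm:prod} then yields
\[
\cM_\delta F(z)\lesssim r^{\nu+1/2}\delta^{-1/2-}+r^\nu\eps^{0-}+\delta\lesssim r^{\nu+1/2}\delta^{-1/2-},
\]
because $\delta\le r$ and $\eps$ is a fixed power of $\delta$.

Applying this twice we get \eqref{Q} with $\nu=1$. In particular
\begin{equation}\label{Q1}
\cM_\mu F(z)\lesssim(|z-z_0|\vee\mu)\,\mu^{-2/3}.
\end{equation}

\emph{Step 2.} For a smooth function $v$, let $Tv$ be the part of its Taylor expansion at $z_0$ spanned by $1$, $x-x_0$, $(x-x_0)^2$ and $t-t_0$. By \eqref{dec} and \eqref{Q1},
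\[
|\partial_t^i\partial_x^jw^\mu|\lesssim\mu^{7/3-2i-j}\qquad\text{on }B(z_0,\mu).
\]
Hence the polynomial $\Pi:=T(w*\rho_{\delta_0})+\sum_{\mu\le\delta_0}Tw^\mu$ is well defined. Let $r=|z-z_0|$. If $\mu>r$, Taylor's formula gives $|w^\mu-Tw^\mu|(z)\lesssim\mu^{7/3}(r/\mu)^3$. If $\mu\le r$, then $|w^\mu(z)|\lesssim r\mu^{4/3}$ and $|Tw^\mu(z)|\lesssim r^2\mu^{1/3}$. Summing over $\mu$ we obtain $w(z)-\Pi(z)=O(r^{7/3})$.

The coefficient of $x-x_0$ in $\Pi$ is $q(z_0)=0$. The partial sums which define $\Pi$ are the polynomials $T(w*\rho_\delta)$. Therefore, by \eqref{Q1},
\[
\cL\Pi=\lim_{\delta\to0}F*\rho_\delta(z_0)=0 .
\]
So $\Pi$ has the form stated in \eqref{taylor}.
\end{proof}

\begin{Theorem}\label{th:max}
Let $h^1,h^2$ be continuous on $[0,T]\times[a,b]$. Suppose that both are solutions with rate $\gamma>1/8$ on $(0,T)\times(a,b)$, with the same $\xi$. Then the maximum and the minimum of $h^1-h^2$ are attained on the parabolic boundary $(\{0\}\times[a,b])\cup([0,T]\times\{a,b\})$.
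\end{Theorem}

\begin{proof}
Let $\eta>0$ and $T'<T$. Suppose that $w-\eta t$ attains its maximum over $[0,T']\times[a,b]$ at a point $z_0$ with $t_0>0$ and $a<x_0<b$. Then $\partial_xw(z_0)=0$, so \eqref{taylor} holds. Varying $x$ gives $c\le0$, while decreasing $t$ gives $c\ge\eta$. This is a contradiction. We let $\eta\to0$ and $T'\to T$. For the minimum we exchange $h^1$ and $h^2$.
\end{proof}

\begin{Remark}
Neither $\xi$ nor the value of the counterterm $\eps^{-1}$ entered the proof. The same argument therefore gives uniqueness of continuous, space periodic solutions with rate $\gamma>1/8$, for an arbitrary forcing.
\end{Remark}

\section{The case of energy solutions}\label{sec:energy}

\subsection{Energy solutions have rate $1/2$}

The first lemma does not use stationarity.

\begin{Lemma}\label{lm:half}
Let $h$ be a continuous random field on $[0,T]\times\R$ with paths in $\mathscr H(O_T)$, and set
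\[
\Gamma^\eps_{s,t}(\psi):=h_t(\psi)-h_s(\psi)-\int_s^t\Big[h_r(\psi'')+\big((\nabla_\eps h_r)^2-\eps^{-1}\big)(\psi)\Big]\ud r-\sqrt2\,(W_t-W_s)(\psi).
\]
Suppose that $\E|\Gamma^\eps_{s,t}(\psi)|^2\le C\eps(t-s)\|\psi\|_{L^2}^2$ for all $\eps$, $s<t$ and $\psi\in C_c^\infty(\R)$. Then $h$ is a.s.\ a solution with rate $1/2$ on $O_T$.
\end{Lemma}

\begin{proof}
Let $\Phi$ be smooth and supported in $B(0,2)$. Let $z=(t,x)$ with $B(z,2\delta)\subset O_T$, and set $\Psi:=\Phi_\delta(z-\cdot)$ and $s:=t-4\delta^2$. Then
\[
R_\eps(h)*\Phi_\delta(z)=-\int_s^{s+8\delta^2}\Gamma^\eps_{s,r}\big(\partial_r\Psi(r,\cdot)\big)\ud r .
\]
Since $\|\partial_r\Psi(r,\cdot)\|_{L^2}\lesssim\delta^{-9/2}\|\Phi\|_{C^1}$, the norm of this variable in $L^2(\Omega)$ is at most $C\eps^{1/2}\delta^{-3/2}\|\Phi\|_{C^1}$. By Lemma \ref{lm:M}(v), $\E\|\cM_\delta R_\eps(h)\|^2_{L^2(K)}\lesssim\eps\delta^{-3}$. So, for every $\kappa>0$, the sum
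\[
\sum_{\eps\le\delta\le\delta_0}\eps^{2\kappa-1}\delta^3\,\|\cM_\delta R_\eps(h)\|^2_{L^2(K)}
\]
over both scales has finite expectation, and is a.s.\ finite. Taking countably many $\kappa$ and $K$ gives \eqref{rate}.
\end{proof}

\begin{Proposition}\label{pr:energy}
Let $u$ be a stationary energy solution. There are a cylindrical $(\mathscr F_t)$-Wiener process $W$ with $M_t(\varphi)=-\sqrt2\,W_t(\varphi')$, and a continuous adapted field $h$ on $[0,T]\times\R$ with $\partial_xh=u$, such that a.s.\ $h$ is a solution with rate $1/2$ and
\begin{equation}\label{growth}
\sup_{t\le T,\ x\in\R}\frac{|h(t,x)|}{1+|x|}<\infty .
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1.} By (S), the variables $u_r(\eps^{-1}1_{(x,x+\eps]})^2-\eps^{-1}$ are centered, have variance $2\eps^{-2}$, and for fixed $r$ are independent at distances larger than $\eps$. Hence
\begin{equation}\label{static}
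\E|\cN^\eps_{s,t}(\psi)|^2\le4\eps^{-1}(t-s)^2\|\psi\|^2_{L^2}.
\end{equation}
The derivatives of test functions are dense in $L^2(\R)$. So (E) holds with an arbitrary $\psi\in L^2(\R)$ in place of $\varphi'$, and $\cN_t(\psi)$ is defined for all such $\psi$. We obtain
\begin{equation}\label{Nbound}
\E|\cN_{s,t}(\psi)-\cN^\eps_{s,t}(\psi)|^2\le C\eps(t-s)\|\psi\|_{L^2}^2,\qquad
\E|\cN_{s,t}(\psi)|^2\le C(t-s)^{3/2}\|\psi\|_{L^2}^2 .
\end{equation}
The second bound follows from the first and \eqref{static} with $\eps=(t-s)^{1/2}\wedge1$. By Kolmogorov's criterion, $\cN(\psi)$ has a continuous version with $\E\sup_t|\cN_t(\psi)|^2\le C\|\psi\|^2_{L^2}$. By density and L\'evy's theorem, $W_t(\varphi'):=-M_t(\varphi)/\sqrt2$ extends to a cylindrical $(\mathscr F_t)$-Wiener process.

Fix $\psi_0\in C_c^\infty((0,1))$ with integral $1$. Let $h_t$ be the primitive of the distribution $u_t$ for which
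\[
h_t(\psi_0)=-\int_0^tu_r(\psi_0')\ud r+\cN_t(\psi_0)+\sqrt2\,W_t(\psi_0).
\]
Every test function is a multiple of $\psi_0$ plus the derivative of a test function. So (M) shows that \eqref{weak} holds for all $\psi$.

\emph{Step 2.} Take $\zeta\in C_c^\infty(\R)$ equal to $1$ on $[-1,2]$. For $j\in\mathbb Z$ set $v_t:=\zeta(\cdot-j)u_t$; the constants below do not depend on $j$. We apply (M) to the functions $\zeta(x-j)e^{ikx}$ and integrate in $k$. By (S) and \eqref{Nbound}, $v_t-v_s$ is the sum of a drift part $A_{s,t}$ and a Gaussian martingale part $M_{s,t}$ such that
\begin{equation}\label{H3}
\E\|A_{s,t}\|^2_{H^{-3}}\le C(t-s)^{3/2},\qquad\E\|M_{s,t}\|^4_{H^{-3}}\le C(t-s)^2 .
\end{equation}
Denote by $\mathcal C^a$ the Besov space $B^a_{\infty,\infty}(\R)$, and let $0<\alpha<\alpha'<1/2$. Let $X$ and $X'$ be the norms of $v_t-v_s$ in $\mathcal C^{-4}$ and in $\mathcal C^{\alpha'-1}$. By \eqref{H3}, $\E(X\wedge1)^4\le C(t-s)^{3/2}$. By (S), all the moments of $X'$ are bounded. Interpolation gives, for some $\tau\in(0,1)$,
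\[
\|v_t-v_s\|_{\mathcal C^{\alpha-1}}\le CX^\tau (X')^{1-\tau}\le C(X\wedge1)^\tau(1+X').
\]
For $p=4/\tau$, H\"older's inequality then yields $\E\|v_t-v_s\|^p_{\mathcal C^{\alpha-1}}\le C(t-s)^{5/4}$. So $v$ is continuous in $\mathcal C^{\alpha-1}$, and $\E\sup_t\|v_t\|^2_{\mathcal C^{\alpha-1}}\le C$.

\emph{Step 3.} Let $\psi_j:=\psi_0(\cdot-j)$. By \eqref{weak}, the process $h_t(\psi_j)$ is continuous and $\E\sup_t|h_t(\psi_j)-h_0(\psi_j)|^2\le C$. With Step 2, this shows that $t\mapsto h_t$ is continuous in $C^\alpha([j,j+1])$ for every $\alpha<1/2$, and that
\[
\E\sup_{t\le T,\ x\in[j,j+1]}|h(t,x)-h_0(\psi_j)|^2\le C .
\]
Since $h_0$ is a Brownian path up to a constant, \eqref{growth} follows from the Borel--Cantelli lemma. Finally $\Gamma^\eps_{s,t}=\cN_{s,t}-\cN^\eps_{s,t}$, so that Lemma \ref{lm:half} applies by \eqref{Nbound}.
\end{proof}

\begin{Remark}\label{rm:chi}
By \eqref{H3}, the $H^{-3}$-valued process $\zeta u$ is the sum of a martingale and a process with zero scalar quadratic variation. It is therefore a $\chi$-Dirichlet process in the sense of \cite{FR}, for every Chi-subspace $\chi$.
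\end{Remark}

By Theorem \ref{th:known}, the proof above applies to $h=\bar h^\beta$ and its driving noise. Hence
\begin{equation}\label{CHrate}
\bar h^\beta\ \text{is a.s.\ a solution with rate }1/2\text{ on }O_T .
\end{equation}

\subsection{Uniqueness}

\begin{Theorem}\label{th:unique}
Let $W$ be a cylindrical Wiener process and $\xi=\partial_tW$. Let $h$ be a continuous random field on $[0,T]\times\R$ such that $h_0$ is independent of $W$. Suppose that a.s.\ $h$ satisfies \eqref{growth} and is a solution with rate $\gamma>1/8$ on $O_T$. Then $h=\bar h^{h_0}$ a.s.
\end{Theorem}

\begin{proof}
Conditioning on $h_0$, we may suppose that $h_0\in\mathcal E$ is deterministic. For deterministic functions, we write $f_n\to f$ in $\mathcal E$ if the convergence is locally uniform and $|f_n(x)|\le A(1+|x|)$ for some $A$ independent of $n$. In that case $\eta_n:=\sup_xe^{-(A+1)|x|}|e^{f_n(x)}-e^{f(x)}|$ tends to zero. By linearity and monotonicity, $|Z^{f_n}-Z^f|\le\eta_nZ^{(A+1)|\cdot|}$. Hence
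\begin{equation}\label{cont}
\bar h^{f_n}\to\bar h^f\quad\text{locally uniformly on }[0,T]\times\R,\ \text{a.s.}
\end{equation}

\emph{Step 1.} Let $\mathcal G$ be the set of $f\in\mathcal E$ such that $\bar h^f$ is a.s.\ a solution with rate $1/2$. It is stable under the addition of constants. By \eqref{CHrate} and Fubini's theorem, $\P(\beta\in\mathcal G)=1$.

Let $f\in\mathcal E$ and $n\ge1$. With positive probability, $|f(0)+\beta-f|\le1/n$ on $[-n,n]$ and $|\beta(x)-\beta(\pm n)|\le1+|x\mp n|$ for $\pm x\ge n$. So there are $f_n\in\mathcal G$ with $f_n\to f$ in $\mathcal E$. We apply Theorem \ref{th:max} to $h$ and $\bar h^{f_n}$, and use \eqref{cont}. It follows that, a.s., the extrema of $h-\bar h^f$ over each rectangle $[0,T]\times[-L,L]$ are attained on its parabolic boundary.

\emph{Step 2.} For $a\in\R$ let $\bar h^{[a]}$ be the Cole--Hopf solution started from $x\mapsto ax$. By translation invariance, the law of the finite random variable $\sup_{t\le T}|\bar h^{[a]}(t,x)-ax|$ does not depend on $x$. Fix an integer $A$ with $|h_0(x)|\le A(1+|x|)$. Then there is a deterministic sequence $L_n\to\infty$ such that, a.s.,
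\begin{equation}\label{barrier}
\sup_{t\le T}|\bar h^{[a]}(t,x)-ax|=o(L_n)\qquad\text{for }a\in\{A,-A\},\ |x|=L_n .
\end{equation}
For an integer $k\ge1$ let $f_k^\pm(x):=h_0(x)\pm2A(|x|-k)^+$. We have $f_k^+(x)\ge A|x|-C_k$ and $f_k^-(x)\le-A|x|+C_k$. By monotonicity,
\[
\bar h^{f_k^+}\ge\max\big(\bar h^{[A]},\bar h^{[-A]}\big)-C_k,\qquad
\bar h^{f_k^-}\le\min\big(\bar h^{[A]},\bar h^{[-A]}\big)+C_k .
\]
Consider the event on which the supremum in \eqref{growth} is less than $A$. There, by \eqref{barrier}, the inequalities $\bar h^{f_k^-}\le h\le\bar h^{f_k^+}$ hold on the parabolic boundary of $[0,T]\times[-L_n,L_n]$ for all large $n$. By Step 1 they hold on $[0,T]\times\R$. Since $f_k^\pm\to h_0$ in $\mathcal E$, \eqref{cont} gives $h=\bar h^{h_0}$ on this event. We conclude by letting $A\to\infty$.
\end{proof}

\begin{Corollary}\label{cor:GJ}
Let $u$ be a stationary energy solution, $W$ the Wiener process determined by its martingale part, and $h_0$ a primitive of $u_0$. Then $u=\partial_x\log Z^{h_0}$ a.s. In particular, pathwise uniqueness and uniqueness in law hold for Definition \ref{def:energy}.
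\end{Corollary}

\begin{proof}
The field $h$ of Proposition \ref{pr:energy} satisfies the hypotheses of Theorem \ref{th:unique}, because $h_0$ is $\mathscr F_0$-measurable.
\end{proof}

\begin{Remark}
Lemma \ref{lm:half} and Theorem \ref{th:unique} identify fields which satisfy the energy estimate out of equilibrium, for any initial condition in $\mathcal E$. This is a uniqueness statement. We have shown that $\bar h^f$ has rate $1/2$ for Wiener-almost every $f$, and we do not prove it for each individual $f$.
\end{Remark}

\section{Non-uniqueness at the rate $1/8$}\label{sec:non}

In this section $\bar h:=\bar h^\beta$, and the filtration is generated by $\beta$ and $W$.

\begin{Theorem}\label{th:nonunique}
Let $\phi\in C_c^\infty(O_T)$ and $\eta>0$. There is a continuous adapted field $w$, vanishing outside a deterministic compact subset of $O_T$, such that $\P(\sup|w-\phi|>\eta)<\eta$ and $\bar h+w$ is a.s.\ a solution with rate $1/8$. In particular Theorem \ref{th:unique} fails for every $\gamma\le1/8$.
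\end{Theorem}

We will cancel an error at scale $\ell$ by a perturbation at scale $\ell^3$ which resonates with $\partial_x\bar h$. Set
\[
\ell_n:=2^{-n^2},\qquad\lambda_n:=\ell_n^3,\qquad\nabla_0:=\partial_x .
\]
Only large values of $n$ are used. Fix a compact rectangle $K\subset O_T$ whose interior contains $\supp\phi+(\{0\}\times[-1,1])$. In almost sure estimates the constants may be random. We say that a smooth function $a$ has \emph{size $A$ at scale $\ell$} if $|\partial_t^i\partial_x^ja|\le C_{ij}A\ell^{-2i-j}$ for all $i,j$. For a compactly supported distribution $f$ and $s>0$ we set
\[
\|f\|_{-s}:=\sup_{\delta\le1}\ \sup_{z\in\R^2}\ \delta^s\cM_\delta f(z).
\]
For every $\alpha<1/2$ we have on $K$, uniformly in $0\le\eps\le1$,
\begin{equation}\label{hb}
\cM_\delta(\nabla_\eps\bar h)\lesssim\delta^{\alpha-1},\qquad
\cM_\delta(\nabla_\eps\bar h-\partial_x\bar h)\lesssim\eps^{1/2}\delta^{\alpha-3/2}.
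\end{equation}
Indeed, $\nabla_\eps\bar h$ is an average of translates of $\partial_x\bar h$, which gives the first bound, and also the second one for $\eps\ge\delta$. For $\eps<\delta$ we move $\nabla_\eps-\partial_x$ onto the test function and get the better bound $\eps\delta^{\alpha-2}$.

\subsection{Resonant fields}

\begin{Lemma}\label{lm:V}
There are smooth adapted fields $V_n$ and numbers $c_{n,\eps}$ with the following properties, almost surely.
\begin{itemize}
\item[(i)] On compact subsets of $O_T$, $V_n$ has size $n\lambda_n^{3/2}$ at scale $\lambda_n$.
\item[(ii)] $|c_{n,\eps}-1|\lesssim\min(1,\eps/\lambda_n)$.
\item[(iii)] If $\eps=0$ or $\eps\ge\lambda_n^2$, and if $\delta\le\ell_n$, then on $K$
\[
\cM_\delta\big(2\nabla_\eps V_n\,\nabla_\eps\bar h-c_{n,\eps}\big)\lesssim\lambda_n^{3/4-}\,\delta^{-3/4}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
We write $\lambda=\lambda_n$. Let $G$ be the heat kernel. Choose $\vartheta\in C_c^\infty((0,1)\times(-1,1))$ with $-2\sqrt2\int G\,\partial_x^2\vartheta=1$, and set $V_n:=\lambda^3\,\xi*\vartheta_\lambda$.

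(i) The Gaussian variable $\xi*\Phi_{2\lambda}(z)$ has norm at most $C\sqrt p\,\lambda^{-3/2}\|\Phi\|_{L^2}$ in $L^p(\Omega)$. By Lemma \ref{lm:M}(ii) and (v), the supremum of $\cM_\lambda\xi$ over a compact set has norm at most $C\sqrt p\,\lambda^{-3/2-3/p}$. We take $p=n^2$ and apply Markov's inequality and the Borel--Cantelli lemma. This gives $\cM_\lambda\xi\lesssim n\lambda^{-3/2}$, hence (i).

(ii) Let $Y$ be as in Theorem \ref{th:known2}. Let $\Delta_\eps$ be the symmetric second difference quotient in $x$, with $\Delta_0=\partial_x^2$. We set
\[
c_{n,\eps}:=-2\sqrt2\,\lambda^3\int J\,\Delta_\eps\vartheta_\lambda .
\]
For $\eps>0$ this is the expectation of $2\nabla_\eps V_n\nabla_\eps Y$ at any point near $K$. By scaling, $c_{n,0}=1$. The function $(\Delta_\eps-\Delta_0)\vartheta_\lambda$ is bounded by $C\lambda^{-5}\min(1,\eps/\lambda)$ and is supported in three balls of radius $\lambda$. The integral of $|J|$ over such a ball is $O(\lambda^2)$. This proves (ii).

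(iii) For $\delta\le\lambda$, Lemma \ref{lm:M}(iv), (i) and \eqref{hb} give the bound $Cn\lambda^{1/2}\delta^{\alpha-1}$, which suffices. Let now $\lambda\le\delta\le\ell_n$. By Theorem \ref{th:known2}, $\cM_\lambda(\nabla_\eps(\bar h-Y))\lesssim\lambda^{0-}$. So Lemma \ref{lm:M}(iv) gives
\[
\cM_\delta\big(\nabla_\eps V_n\,\nabla_\eps(\bar h-Y)\big)\lesssim\lambda^{1/2-},
\]
which suffices because $\delta^{3/4}\le\lambda^{1/4}$.

It remains to estimate $U:=2\nabla_\eps V_n\nabla_\eps Y-c_{n,\eps}$. Let first $\eps>0$, and denote by $C_V$ and $C_Y$ the covariance functions of $\nabla_\eps V_n$ and $\nabla_\eps Y$. For a test function $\Psi$, the variable $U(\Psi)$ lies in the second Wiener chaos, and
\[
\E\,U(\Psi)^2\le8\iint|\Psi(z)\Psi(z')|\,|C_V(z,z')|\,|C_Y(z,z')|\ud z\ud z' .
\]
The function $C_V(z,\cdot)$ is $O(\lambda)$ and is supported in three balls of radius $2\lambda$. Since $|\partial_xJ(z)|\lesssim|z|^{-2}$, the function $|C_Y(z,\cdot)|$ is bounded by an average of translates of $C|\cdot|^{-1}$. Its integral over a ball of radius $2\lambda$ is therefore $O(\lambda^2)$. Hence $\E\,U(\Psi)^2\lesssim\lambda^3\|\Psi\|_{L^1}\|\Psi\|_\infty$. Letting $\eps\to0$, we see that this also holds for $\eps=0$.

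By hypercontractivity and Lemma \ref{lm:M}(ii), (v), the norm of $\sup_K\cM_\delta U$ in $L^p(\Omega)$ is at most $C_p\,\delta^{-3/p}(\lambda/\delta)^{3/2}$ for every $p\ge2$. For given $n$ there are $O(n^4)$ pairs $(\eps,\delta)$ to consider. The Borel--Cantelli lemma gives $\sup_K\cM_\delta U\lesssim\lambda^{3/2-}\delta^{-3/2}$, which completes the proof.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{th:nonunique}]
\emph{Step 1.} Fix a large integer $n_0$ and set $w^{(n_0)}:=\phi$. For $n\ge n_0$ define recursively
\begin{gather*}
Q_n:=\min\big((\partial_xw^{(n)})^2,n\big),\qquad
D_n:=\cL w^{(n)}-2\,\partial_xw^{(n)}\,\partial_x\bar h-Q_n,\\
a_{n+1}:=D_n*\rho_{\ell_{n+1}},\qquad w_{n+1}:=a_{n+1}V_{n+1},\qquad w^{(n+1)}:=w^{(n)}+w_{n+1}.
\end{gather*}
The functions $w^{(n)}$ are smooth, so the product in $D_n$ is well defined. They are adapted, because $\rho$ vanishes for $t\le0$. Their supports stay within distance $\sum_{n>n_0}\ell_n$ of $\supp\phi$. With
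\[
E_{n,\eps}:=2\nabla_\eps w_n\,\nabla_\eps\bar h-c_{n,\eps}\,a_n
\]
we have, for $n>n_0$,
\begin{equation}\label{rec}
D_n=\big(D_{n-1}-D_{n-1}*\rho_{\ell_n}\big)+\cL w_n-E_{n,0}-(Q_n-Q_{n-1}).
\end{equation}

\emph{Step 2.} We estimate one stage, with constants independent of $n$ and $n_0$. Write $\lambda=\lambda_n$, $\ell=\ell_n$, and
\[
x_n:=\|D_n\|_{-3/4},\qquad A_n:=\ell^{-3/4}x_{n-1}=\lambda^{-1/4}x_{n-1}.
\]
Then $a_n$ has size $A_n$ at scale $\ell$, and $w_n$ has size $nA_n\lambda^{3/2}$ at scale $\lambda$. It follows that $\cM_\delta(\cL w_n)\lesssim nA_n\lambda^{3/2}(\delta\vee\lambda)^{-2}$, so
\begin{equation}\label{e1}
\|\cL w_n\|_{-s}\lesssim nA_n\lambda^{s-1/2},\qquad0<s\le2 .
\end{equation}
The discrete Leibniz rule gives
\[
E_{n,\eps}=a_n\big(2\nabla_\eps V_n\,\nabla_\eps\bar h-c_{n,\eps}\big)+2\,\nabla_\eps a_n\,V_n(\cdot,\cdot+\eps)\,\nabla_\eps\bar h .
\]
We apply Lemma \ref{lm:M}(iv) to both terms. By Lemma \ref{lm:V}(iii), the first has $\|\cdot\|_{-3/4}$ norm $\lesssim A_n\lambda^{3/4-}\ell^{-3/4}$. In the second, the factor in front of $\nabla_\eps\bar h$ has size $nA_n\ell^{-1}\lambda^{3/2}$ at scale $\lambda$, so by \eqref{hb} its norm is $\lesssim A_n\lambda^{2/3-}$. Therefore
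\begin{equation}\label{e2}
\|E_{n,\eps}\|_{-3/4}\lesssim A_n\lambda^{1/2-}\qquad\text{if }\eps=0\text{ or }\eps\ge\lambda^2 .
\end{equation}
For $\eps\le\lambda$ we write
\[
E_{n,\eps}-E_{n,0}=2(\nabla_\eps w_n-\partial_xw_n)\nabla_\eps\bar h+2\,\partial_xw_n(\nabla_\eps\bar h-\partial_x\bar h)-(c_{n,\eps}-1)a_n .
\]
At scale $\lambda$, the function $\nabla_\eps w_n-\partial_xw_n$ has size $nA_n\eps\lambda^{-1/2}$, and $\partial_xw_n$ has size $nA_n\lambda^{1/2}$. Lemma \ref{lm:M}(iv), \eqref{hb} and Lemma \ref{lm:V}(ii) give
\begin{equation}\label{e3}
\|E_{n,\eps}-E_{n,0}\|_{-9/8}\lesssim A_n\,\eps^{1/2}\lambda^{-1/2-},\qquad\eps\le\lambda .
\end{equation}

\emph{Step 3.} By \eqref{hb}, $x_{n_0}\lesssim1$. By \eqref{rec}, \eqref{e1} with $s=3/4$, \eqref{e2} and $0\le Q_n\le n$, we have $x_n+1\le Cn(x_{n-1}+1)$. So $x_n\le C^{n+1}n!\lesssim\lambda_n^{0-}$, uniformly in $n_0$. Consequently
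\begin{equation}\label{size}
A_n\lesssim\lambda_n^{-1/4-},\qquad|\partial_t^i\partial_x^jw_n|\lesssim\lambda_n^{5/4-2i-j-}.
\end{equation}
The series $w:=\phi+\sum_{n>n_0}w_n$ converges uniformly, together with its derivative in $x$. In particular $\bar h+w\in\mathscr H(O_T)$. Moreover $\sup|w-\phi|\to0$ a.s.\ as $n_0\to\infty$. We fix $n_0$ such that $\P(\sup|w-\phi|>\eta)<\eta$.

Since the functions $\partial_xw^{(n)}$ are uniformly bounded, for large $n$ we have $Q_n=(\partial_xw^{(n)})^2$ and $|Q_n-Q_{n-1}|\lesssim\lambda_n^{1/4-}$. We return to \eqref{rec} and use Lemma \ref{lm:moll}, \eqref{e1} and \eqref{e2}. This gives
\begin{equation}\label{Dn}
\|D_n\|_{-9/8}\lesssim\ell_n^{3/8}x_{n-1}+\lambda_n^{3/8-}+\lambda_n^{1/4-}\lesssim\lambda_n^{1/8-}.
\end{equation}
As $\lambda_{n-1}\lesssim\lambda_n^{1-}$, we also have $\|a_n\|_{-9/8}\lesssim\|D_{n-1}\|_{-9/8}\lesssim\lambda_n^{1/8-}$.

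\emph{Step 4.} We have $R_\eps(\bar h+w)=R_\eps(\bar h)+S_\eps$, where
\[
S_\eps:=\cL w-2\nabla_\eps w\,\nabla_\eps\bar h-(\nabla_\eps w)^2 .
\]
In view of \eqref{CHrate}, it is enough to prove that $\|S_\eps\|_{-9/8}\lesssim\eps^{1/8-}$. For small $\eps$ let $n$ be such that $\lambda_{n+1}<\eps\le\lambda_n$. Then $\lambda_n\lesssim\eps^{1-}$, $n\lesssim\eps^{0-}$, and
\begin{align*}
S_\eps=D_n&+\sum_{j>n}\big(\cL w_j-E_{j,\eps}-c_{j,\eps}a_j\big)
-\sum_{n_0<j\le n}\big(E_{j,\eps}-E_{j,0}+(c_{j,\eps}-1)a_j\big)\\
&-2\big(\nabla_\eps\phi\,\nabla_\eps\bar h-\partial_x\phi\,\partial_x\bar h\big)+\big(Q_n-(\nabla_\eps w)^2\big).
\end{align*}
We estimate the five terms in the norm $\|\cdot\|_{-9/8}$.
\begin{itemize}
\item The term $D_n$ is covered by \eqref{Dn}.
\item In the first sum, the $j$-th term is $\lesssim\lambda_j^{1/8-}$ by \eqref{e1}, \eqref{e2} and Step 3.
\item In the second sum, $(c_{j,\eps}-1)a_j$ is $\lesssim\eps\lambda_j^{-7/8-}$. The difference $E_{j,\eps}-E_{j,0}$ is $\lesssim\lambda_j^{1/4-}$ if $\lambda_j\le\eps^{1/2}$, by \eqref{e2}. It is $\lesssim\eps^{1/2}\lambda_j^{-3/4-}$ if $\lambda_j>\eps^{1/2}$, by \eqref{e3}. Each of these bounds is $\lesssim\eps^{1/8-}$, and there are at most $n$ terms.
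\item The term with $\phi$ is $\lesssim\eps^{1/2}$, by \eqref{hb} and Lemma \ref{lm:M}(iv).
\item The last term is $\lesssim\eps^{1/4-}$, because \eqref{size} gives $|\partial_xw^{(n)}-\nabla_\eps w|\lesssim\eps^{1/4-}$.
\end{itemize}
This completes the proof.
\end{proof}

\begin{Remark}
By \eqref{size}, $w$ is H\"older continuous in time with every exponent less than $5/8$, so it has zero quadratic variation. Tested against any $\psi$, the solutions $\bar h$ and $\bar h+w$ are thus Dirichlet processes with the same initial value and the same martingale part.
\end{Remark}

\begin{small}

\appendix
\section{Some estimates on test functions}\label{app}

\subsection{Decomposition of the heat kernel}

Let $G(t,x):=(4\pi t)^{-1/2}e^{-x^2/4t}1_{t>0}$. It is smooth away from the origin and satisfies $\delta^2G_\delta=G$. Let $J$ be the product of $G$ with a smooth function supported in $B(0,1)$ and equal to $1$ near the origin. We define $\rho$ as the Dirac mass at the origin minus $\cL J$, and $\sigma:=J-\frac14J_{1/2}$.

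\begin{Lemma}\label{lm:dec}
The functions $\rho$ and $\sigma$ are smooth, are supported in $B(0,1)$ and vanish for $t\le0$. Moreover $\int\rho=1$ and
\begin{equation}\label{tele}
\mu^2\cL\sigma_\mu=\rho_{\mu/2}-\rho_\mu .
\end{equation}
Consequently \eqref{dec} holds for every continuous $w$, with $F=\cL w$.
\end{Lemma}

\begin{proof}
Both $\rho$ and $\sigma$ vanish near the origin, so they are smooth. The compactly supported distribution $\cL J$ has zero integral, whence $\int\rho=1$. By scaling, $\cL(\mu^2J_\mu)$ is the Dirac mass minus $\rho_\mu$, and this gives \eqref{tele}. The series in \eqref{dec} therefore telescopes, and $w*\rho_\mu\to w$ locally uniformly. The bounds in \eqref{dec} hold because each derivative of $\sigma$ is a multiple of an element of $\mathcal T$.
\end{proof}

\subsection{Basic properties of $\cM_\delta$}

\begin{Lemma}\label{lm:M}
Let $f$ be a distribution. The following holds whenever the quantities are defined.
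\begin{itemize}
\item[(i)] If $f$ is a function, $\cM_\delta f(z)\le4\Av_{z,\delta}|f|$. If $B(z,\delta)\subset B(z',k\delta)$ with $k\in\{2,4\}$, then $\cM_\delta f(z)\le C\cM_{k\delta}f(z')$.
\item[(ii)] If $1\le p\le p'\le\infty$ and $K'$ contains the $\delta$-neighbourhood of $K$, then
\[
\|\cM_\delta f\|_{L^{p'}(K)}\le C\delta^{3/p'-3/p}\|\cM_{2\delta}f\|_{L^p(K')} .
\]
\item[(iii)] If $\mu\le\delta$, then $\cM_\delta f(z)\le C\Av_{z,2\delta}\cM_\mu f$.
\item[(iv)] If $a$ is smooth and $|\partial_t^i\partial_x^ja|\le A\ell^{-2i-j}$ for $i+j\le4$, then $\cM_\delta(af)\le CA\sup\cM_{\delta\wedge\ell}f$. The supremum is taken over the $\ell$-neighbourhood of $\supp a$.
\item[(v)] Let $f$ be random and $p\ge1$. Suppose that $\|f*\Phi_\delta(z)\|_{L^p(\Omega)}\le m\|\Phi\|_{C^1}$ for all smooth $\Phi$ supported in $B(0,2)$. Then $\|\cM_\delta f(z)\|_{L^p(\Omega)}\le Cm$.
\end{itemize}
The constants do not depend on $p$ or $p'$.
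\end{Lemma}

\begin{proof}
Item (i) follows from the definition, by translating and rescaling the test function. Averaging it over $z'\in B(z,\delta)$ gives (ii) for $p'=\infty$. The choice $z'=z$ gives (ii) for $p'=p$, and the other cases follow by H\"older's inequality.

For (iii) we write
\[
\Phi_\delta(z-\cdot)=\int_{B(z,2\delta)}\Phi_\delta(z-\cdot)\,\rho_\mu(z'-\cdot)\ud z' .
\]
The integrand has the form $C\delta^{-3}\tilde\Phi_\mu(z'-\cdot)$ with $\tilde\Phi\in\mathcal T$.

In (iv), if $\delta\le\ell$, the function $a\,\Phi_\delta(z-\cdot)$ has the form $CA\,\tilde\Phi_\delta(z-\cdot)$ with $\tilde\Phi\in\mathcal T$. The case $\delta>\ell$ then follows from (iii).

For (v), let $(e_k)_{k\in\mathbb Z^2}$ be the Fourier basis of $[-2,2]^2$, and let $\Theta\in C_c^\infty((-2,2)^2)$ be equal to $1$ on $B(0,1)$. Every $\Phi\in\mathcal T$ can be written as $\sum_kc_k\Theta e_k$ with $|c_k|\le C(1+|k|)^{-4}$. Hence
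\[
\cM_\delta f(z)\le C\sum_k(1+|k|)^{-4}\,|f*(\Theta e_k)_\delta(z)| .
\]
Since $\|\Theta e_k\|_{C^1}\le C(1+|k|)$, the claim follows from Minkowski's inequality.
\end{proof}

\begin{Lemma}\label{lm:moll}
For a compactly supported distribution $f$ and a dyadic $\ell\le1$,
\[
\|f-f*\rho_\ell\|_{-9/8}\le C\ell^{3/8}\|f\|_{-3/4}.
\]
\end{Lemma}

\begin{proof}
For $\delta\le\ell$ we use $\cM_\delta(f-f*\rho_\ell)\le C\delta^{-3/4}\|f\|_{-3/4}$. For $\delta>\ell$ and $\Phi\in\mathcal T$, \eqref{tele} gives
\[
(f-f*\rho_\ell)*\Phi_\delta=\sum_{\mu\le\ell}\mu^2\,(f*\sigma_\mu)*\cL\Phi_\delta .
\]
This is bounded by $C\ell^{5/4}\delta^{-2}\|f\|_{-3/4}\le C\ell^{3/8}\delta^{-9/8}\|f\|_{-3/4}$.
\end{proof}

\end{small}
\end{document}
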